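\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Crushed ice and the 3D Anderson Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet Laplacian in a three-dimensional domain with Poissonian holes of radius $r$ and density of order $r^{-2}$ converges, after a shift of the energy, to the Anderson Hamiltonian with white noise potential. The proof compares two chaos expansions whose coefficients are given by truncated annealed polymers.
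\end{abstract}

\maketitle

\section{Introduction and main result}

Consider the Dirichlet Laplacian in a randomly perforated domain,
\begin{equation}\label{e.H}
H_r=-\tfrac12\Delta\quad\text{on}\quad U\setminus\bigcup_{y\in\omega}\{x:|x-y|\le r\},
\end{equation}
where $U\subset\R^3$ is a bounded Lipschitz domain and $\omega$ is a Poisson process on $\R^3$ of intensity $\nu$. The study of the spectrum as $r\to0$ and $\nu\to\infty$, for this model or for a fixed number of independent holes, is known as the crushed ice problem. Kac \cite{Kac} and Rauch and Taylor \cite{RT} showed that when $\nu r$ is fixed, the holes act in the limit as the constant potential $2\pi\nu r$. Around this limit there are Gaussian fluctuations of size $r\sqrt\nu$, found by Figari, Orlandi and Teta \cite{FOT}. Ozawa \cite{Ozawa} reached densities $\nu=r^{-b}$ with $b$ somewhat larger than $1$. See \cite{BF} for recent work on the eigenvalue fluctuations.

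The size $r\sqrt\nu$ becomes comparable to the eigenvalue spacing when
\begin{equation}\label{e.nu}
\nu=\Big(\frac{\beta}{2\pi r}\Big)^2,\qquad \beta>0\ \text{fixed},
\end{equation}
which is assumed from now on. A standard physical heuristic \cite{LGP} suggests that the holes should then act as a white noise potential. To define this operator, let $\xi$ be a white noise on $\R^3$. Let $\varphi\ge0$ be smooth, radial and supported in the unit ball, with $\int\varphi=1$. Put $\varphi_r=r^{-3}\varphi(\cdot/r)$, $G(x)=(2\pi|x|)^{-1}$ and $\Lambda=\log r^{-1}$. With Dirichlet conditions on $\partial U$, define
\begin{equation}\label{e.Ht}
\tilde H_r=-\tfrac12\Delta+\beta\,\varphi_r\star\xi+C_r,\qquad
C_r=\frac{\beta^2}{r}\int\varphi\,(G\star\varphi)+\frac{\beta^4}{2\pi^2}\Lambda .
\end{equation}
There is a random self-adjoint operator $\mathcal H$ on $L^2(U)$, bounded below and with compact resolvent, such that $\tilde H_r\to\mathcal H$ in the norm resolvent sense and $\lambda_k(\tilde H_r)\to\lambda_k(\mathcal H)$ for each $k$, both in probability. Here $\lambda_k$ denotes the $k$-th lowest eigenvalue. This is proved in \cite{Labbe} for cubes and in \cite{MvZ} for bounded domains. After $\Delta$ is replaced by $\frac12\Delta$, the renormalization constants used there (see also \cite{HL}) differ from $C_r$ by a convergent quantity. The operator $\mathcal H$ is the Anderson Hamiltonian.

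Invariance principles for white noise potentials, such as \cite{CGP,MP} in the plane, concern potentials that are weak on the microscopic scale. A hard obstacle is not weak on any scale comparable to its radius. To our knowledge, the limit of \eqref{e.H} in the regime \eqref{e.nu} has not been identified before. Theorem~\ref{t.main} shows that it is $\mathcal H$.

The main idea comes from Gu and Huang \cite{GH}. They observed that the chaos coefficients of the 2D parabolic Anderson model are occupation densities of an annealed polymer, so that their norms are moments of the intersection of two such polymers. In three dimensions the annealed moments blow up \cite{GX}. We therefore use the expansion at a time which is a small power of $r$, and for a truncated set of paths.

\subsection{Elements of Wiener and Poisson chaos}

The facts below can be found in \cite{LP,Nualart}. We write $\la\cdot,\cdot\ra$ and $|\cdot|_2$ for the $L^2$ product and norm on Euclidean spaces, and $\EE$ for the expectation over $\omega$ and $\xi$.

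For symmetric $f\in L^2(\R^{3k})$, let $I_k(f)$ be the multiple integral with respect to $\nu^{-1/2}(\omega-\nu\,dx)$, and $\tilde I_k(f)$ the one with respect to $\xi$. In each family, integrals of different orders are orthogonal, and the second moment is $k!|f|_2^2$. For bounded $S\subset\R^3$ and $h\in L^2(\R^3)$,
\begin{equation}\label{e.exp}
\begin{aligned}
1_{\{\omega\cap S=\emptyset\}}&=e^{-\nu|S|}\sum_{k\ge0}\frac{(-1)^k}{k!}I_k\big((\sqrt\nu\,1_S)^{\otimes k}\big),\\
e^{-\xi(h)}&=e^{|h|_2^2/2}\sum_{k\ge0}\frac{(-1)^k}{k!}\tilde I_k(h^{\otimes k}).
\end{aligned}
\end{equation}
On a Wiener chaos of fixed order, with values in a Hilbert space, all $L^p(\EE)$ norms with $2\le p<\infty$ are equivalent (hypercontractivity).

\subsection{Wiener sausage and annealed polymers}

Let $B$ be a Brownian motion in $\R^3$, with heat kernel $p_s$. We write $\E_x$ when it starts from $x$, $\E_{x,y}$ for the bridge, and $\|\cdot\|_p$ for $L^p$ norms of path functionals. For a time interval $I$, let $S(I)$ be the closed $r$-neighbourhood of $B(I)$, and define
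\[
\ell(I)=\sqrt\nu\,1_{S(I)},\qquad \tilde\ell(I)=\beta\int_I\varphi_r(B_u-\cdot)\,du .
\]
The energy shift will be
\begin{equation}\label{e.mu}
\mu_r=\frac{\beta^2}{2\pi r}-\frac{\beta^4}{2\pi^2}\Lambda+c_*\beta^4,
\end{equation}
where the constant $c_*$, which depends only on $\varphi$, is defined in \eqref{e.cstar}. The weights of the two annealed polymers are $e^X$ and $e^{\tilde X}$, with
\[
X(I)=\mu_r|I|-\nu|S(I)|,\qquad \tilde X(I)=\tfrac12|\tilde\ell(I)|_2^2-C_r|I| .
\]
For adjacent intervals they obey the same rule:
\begin{equation}\label{e.add}
\begin{aligned}
X(I_1\cup I_2)&=X(I_1)+X(I_2)+\la\ell(I_1),\ell(I_2)\ra,\\
\tilde X(I_1\cup I_2)&=\tilde X(I_1)+\tilde X(I_2)+\la\tilde\ell(I_1),\tilde\ell(I_2)\ra .
\end{aligned}
\end{equation}

Let $P_s=e^{-s(H_r-\mu_r)}$, extended by zero on the holes, and $\tilde P_s=e^{-s\tilde H_r}$. Both act on $L^2(U)$. Let $\chi$ be the indicator of $B([0,s])\subset U$, and omit the interval from the notation when it is $[0,s]$. The Feynman--Kac formula and \eqref{e.exp} give the kernel
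\begin{equation}\label{e.chaos}
P_s(x,y)=\sum_{k\ge0}\frac{(-1)^k}{k!}I_k\Big(p_s(x-y)\,\E_{x,y}\big[\chi\,e^{X}\ell^{\otimes k}\big]\Big).
\end{equation}
The same formula holds for $\tilde P_s$, with $\tilde I_k,\tilde X,\tilde\ell$. These are the analogues of the expansion in \cite{GH}. We can now state the result.

\begin{theorem}\label{t.main}
Assume \eqref{e.nu}. The Poisson processes can be coupled with $\xi$ so that, for every $k\ge1$ and $s>0$,
\[
\lambda_k(H_r)-\mu_r\to\lambda_k(\mathcal H),\qquad \big\|e^{-s(H_r-\mu_r)}-e^{-s\mathcal H}\big\|\to0
\]
in probability as $r\to0$, where $\|\cdot\|$ is the operator norm on $L^2(U)$. Moreover, there is $a>0$ such that, for every $k$,
\[
|\lambda_k(H_r)-\mu_r-\lambda_k(\tilde H_r)|\le r^a
\]
with probability tending to one.
\end{theorem}

\begin{remark}
In particular, the shifted eigenvalues converge jointly in law. The limit is no longer Gaussian: for a cube, $\log\mathbb P(\lambda_1(\mathcal H)<-x)$ is of order $-\sqrt x$ \cite{Labbe}. The first term of \eqref{e.mu} is the capacity term $2\pi\nu r$. The second reflects the logarithm in the variance of the Wiener sausage \cite{LG88}.
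\end{remark}

\begin{remark}
One cannot pass to the limit directly in \eqref{e.chaos}. A ball of radius $r^{2/5}$ is free of holes with probability at least $e^{-Cr^{-4/5}}$. Hence $\EE\|P_s\|\ge e^{s\mu_r-Cr^{-4/5}}\to\infty$ whenever $r^{1/6}\le s\le1$.
\end{remark}

\begin{remark}
Several other ingredients are borrowed. The dyadic use of \eqref{e.add} goes back to Varadhan \cite{Var}. Lemma~\ref{l.V}(c) is a quantitative form of Le Gall's approximation of intersection local times by sausages \cite{LG86}, proved with stochastic calculus as in \cite{LG88}. Discarding paths to obtain exponential moments of intersections is used in the plane by Quastel, Ram\'\i rez and Vir\'ag \cite{QRV}. The doubling argument in Lemma~\ref{l.trunc} is in the spirit of \cite{Lyons}.
\end{remark}

\section{Proof of the main result}

A number is called \emph{dyadic} if it is at most $1$ and equals $2^jr^2$ for an integer $j\ge0$. A dyadic interval is $[is,(i+1)s]$ with $s$ dyadic and $i$ an integer. Let $\delta\in(0,10^{-4}]$, to be chosen later, and let $t$ be the largest dyadic number below $r^\delta$.

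Throughout, $r$ is small, and ``with high probability'' means with probability tending to one. The symbol $\les$ hides constants that may depend on $\beta,U,\varphi,\delta$ and on the order of a moment. The exponent $c>0$ may change from line to line, but it never depends on $\delta$.

To define the coupling, partition $\R^3$ into cubes of side $r^{1/4}$, called \emph{cells}. Let the number of points of $\omega$ in a cell $Q$ be the nondecreasing function of $\xi(Q)$ that is Poisson with mean $\nu|Q|\asymp r^{-5/4}$. Place these points independently and uniformly in $Q$. By the $L^1$ Berry--Esseen bound, the standardized versions of $\omega(Q)$ and $\xi(Q)$ are at $L^1$ distance $O(r^{5/8})$. Their fourth moments are bounded, so their correlation $\varrho$ satisfies
\begin{equation}\label{e.rho}
1-\varrho\les r^{5/12}.
\end{equation}

The theorem follows once we show that, with high probability,
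\begin{equation}\label{e.goal}
\|P_t-\tilde P_t\|\le t^{5/4}.
\end{equation}
Indeed, by the min-max principle $|e^{-t(\lambda_k(H_r)-\mu_r)}-e^{-t\lambda_k(\tilde H_r)}|\le t^{5/4}$. Since $\lambda_k(\tilde H_r)$ converges in probability, the two exponents differ by at most $2t^{5/4}$ with high probability. This gives both statements on eigenvalues. For $n=\lfloor s/t\rfloor$,
\[
\|P_{nt}-\tilde P_{nt}\|\le n\,t^{5/4}\big(e^{-t\lambda_1(\tilde H_r)}+t^{5/4}\big)^{n-1}\to0 .
\]
We have $P_s=(P_{nt})^{s/(nt)}$, and $x^{s/(nt)}\to x$ uniformly on bounded subsets of $[0,\infty)$. Thus $\|P_s-\tilde P_s\|\to0$, while $\tilde P_s\to e^{-s\mathcal H}$ in norm by the results quoted after \eqref{e.Ht}.

To prove \eqref{e.goal}, we truncate and then discretize the path. For $V\ge0$ let
\[
\K(V)=\sup_z\int\frac{V(y)}{|y-z|}\,dy .
\]
For dyadic $s\le t$, define the event and the weight
\[
\Gamma_s=\big\{X\le1,\ \K(\ell)\le t^{1/3},\ |B_s-B_0|\le t^{0.49}\big\},\qquad F_s=e^{X}1_{\Gamma_s},
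\]
with $X$ and $\ell$ taken on $[0,s]$. Let $A_s$ be given by \eqref{e.chaos} with $F_s$ in place of $e^X$. This is the Feynman--Kac formula restricted to $\Gamma_s$. Define $\tilde\Gamma_s,\tilde F_s,\tilde A_s$ in the same way. By Lemmas~\ref{l.V}(b) and \ref{l.X}, $X$, $\K(\ell)$ and $B_s-B_0$ have $L^p$ norms $\les\sqrt t\,\Lambda$ for all $p$. The same is true of $\tilde X$ and $\K(\tilde\ell)$. Hence
\begin{equation}\label{e.bad}
\PP(\Gamma_s^c)+\PP(\tilde\Gamma_s^c)=O(r^N)\quad\text{for every }N.
\end{equation}

Let $\sigma$ be the largest dyadic number below $r^{1/2}$, and let $\G$ be generated by $(B_{i\sigma})_{i\ge0}$. Write $[u]$ for the largest multiple of $\sigma$ not exceeding $u$, and $[y]$ for the centre of the cell of $y$. With $\eta=r^{1/1000}$, set
\[
\hat\ell(I)=\varphi_\eta\star\tilde\ell(I),\qquad \ell^\circ(I)(y)=\beta\int_I\varphi_\eta(B_{[u]}-[y])\,du .
\]
Let $\chi^\circ$ be the indicator that $B_{i\sigma}\in U$ for all $i\sigma\le t$. For a bounded functional $F$ of the increments of $B$ on $[0,t]$, let $R_k[F]$ be the operator with kernel
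\[
\frac{(-1)^k}{k!}\tilde I_k\Big(p_t(x-y)\,\E_{x,y}\big[\chi^\circ F\,(\ell^\circ)^{\otimes k}\big]\Big).
\]
The proof of \eqref{e.goal} rests on three lemmas.

\begin{lemma}\label{l.trunc}
With high probability, $\|P_t-A_t\|\le r^{20}$ and $\|\tilde P_t-\tilde A_t\|\le r^{20}$.
\end{lemma}

\begin{lemma}\label{l.replace}
In Hilbert--Schmidt norm,
\[
\EE\Big\|A_t-\sum_{k\le20}R_k[F_t]\Big\|_\HS^2+\EE\Big\|\tilde A_t-\sum_{k\le20}R_k[\tilde F_t]\Big\|_\HS^2\les t^{-3/2}(t^7+r^c).
\]
\end{lemma}

\begin{lemma}\label{l.polymer}
The function $F^\circ=\E[F_t-\tilde F_t\,|\,\G]$ satisfies $\|F^\circ\|_4\les t^{3/2}\Lambda^3+r^c$.
\end{lemma}

We first record how chaos norms are computed. Let $\Q_x$ be the law of the pair $(B,B')$ on $[0,s]$ defined by
\[
p_{2s}(0)\,\Q_x=\int p_s(x-y)^2\,\PP_{x,y}^{\otimes2}\,dy .
\]
Thus $B$ and $B'$ are the two halves of a Brownian loop. A prime denotes a functional of $B'$. Let $T_k$ be the $k$-th term of \eqref{e.chaos}, for either kind of integral, with $\chi e^X$ replaced by a functional $\Phi$ that vanishes unless $B_s\in U$, and with $\ell$ replaced by a path-dependent function $m$. By the isometry, for $Q\subset U$,
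\begin{equation}\label{e.HS}
\EE\|1_QT_k\|_\HS^2=\frac{p_{2s}(0)}{k!}\int_Q\Q_x\big[\Phi\Phi'\la m,m'\ra^k\big]dx .
\end{equation}
Since $p_{s/2}\le8p_{2s}(0)$, the measure $\Q_x$ has the following property, which also holds with $B$ and $B'$ exchanged.

\smallskip
\noindent(L) \emph{The pair formed by $B'$ and the first half of $B$ has density at most $8$ with respect to two independent Brownian motions from $x$. The same holds for $B'$ and the time-reversed second half of $B$, the latter now being compared with a Brownian motion started from $B'_s$.}
\smallskip

Let $m$ be $\ell$ or $\tilde\ell$, and let $\Phi=\chi F$, where $F$ vanishes unless $\K(m)\le2t^{1/3}$. The function $m$ is at most the sum of its versions on the two halves of $[0,s]$. So (L) and Lemma~\ref{l.V}(a) give
\[
\Q_x\big[1_{\{\K(m')\le2t^{1/3}\}}\la m,m'\ra^{2k}\big]\le8\,(2k)!\,(Ct^{1/3})^{2k}.
\]
By H\"older's inequality and $\sqrt{(2k)!}\le2^kk!$,
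\begin{equation}\label{e.geo}
\EE\|T_k\|_\HS^2\le Cs^{-3/2}\|F\|_4^2\,(Ct^{1/3})^k,
\end{equation}
with $C$ independent of $k$.

\medskip
\noindent\emph{Proof of \eqref{e.goal}.} Choose $\delta$ so that $r^c\les t^7$ in Lemmas~\ref{l.replace} and \ref{l.polymer}. Since $\chi^\circ$, $\ell^\circ$ and $B_t$ are $\G$-measurable, $R_k[F_t]-R_k[\tilde F_t]=R_k[F^\circ]$. By Lemmas~\ref{l.trunc} and \ref{l.replace}, with high probability
\[
\|P_t-\tilde P_t\|\le t^2+\sum_{k\le20}\|R_k[F^\circ]\| .
\]
Partition $U$ into $O(t^{-3/2})$ sets $Q$ using a cubic grid of side $\sqrt t$. By \eqref{e.HS}, (L) and Lemmas~\ref{l.loop} and \ref{l.polymer},
\[
\EE\|1_QR_k[F^\circ]\|_\HS^2\les\|F^\circ\|_4^2\les t^{2.8}.
\]
Hypercontractivity and a union bound give $\max_Q\|1_QR_k[F^\circ]\|\le t^{1.35}$ with high probability. The kernel of $R_k[F^\circ]$ vanishes for $|x-y|>t^{0.49}$, and each point lies within this distance of $O(t^{-0.03})$ of the sets $Q$. Therefore $\|R_k[F^\circ]\|\les t^{1.35-0.015}$, and \eqref{e.goal} follows.

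\medskip
\noindent\emph{Proof of Lemma~\ref{l.trunc}.} The argument is identical for the two models, and we write it for $P_t$. Let $s_j=2^jr^2$ for $0\le j\le J$, where $s_J=t$. We claim that with high probability, for all admissible $j$,
\begin{equation}\label{e.three}
\|A_{s_j}\|\le r^{-3},\qquad\|P_{s_0}-A_{s_0}\|\le r^{30},\qquad\|A_{s_{j+1}}-A_{s_j}^2\|\le r^{30}.
\end{equation}
There are $O(\Lambda)$ values of $j$, so it is enough to estimate second moments.

Since $F_s\le e$, \eqref{e.geo} gives $\EE\|A_s\|_\HS^2\les r^{-3}$. At time $s_0=r^2$, the sum over $k$ of \eqref{e.HS} involves $e^{X+X'+\la\ell,\ell'\ra}$. This is at most $e^{2\mu_rr^2}\les1$. Its Gaussian counterpart is also bounded, because $|\tilde\ell|_2^2\les r$. The second bound thus follows from (L) and \eqref{e.bad}.

For the third, let $\Gamma^*$ be the event that $\Gamma_s$ occurs both for the path on $[0,s]$ and for the path on $[s,2s]$. By the Markov property, $A_{2s}-A_s^2$ is given by \eqref{e.chaos} at time $2s$, with $e^X$ replaced by
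\[
F=e^{X([0,2s])}\big(1_{\Gamma_{2s}}-1_{\Gamma^*}\big).
\]
This functional vanishes unless $\K(\ell([0,2s]))\le2t^{1/3}$. On $\Gamma^*$, by \eqref{e.add},
\[
X([0,2s])\le2+\la\ell([0,s]),\ell([s,2s])\ra,\qquad \K(\ell([0,s]))\le t^{1/3}.
\]
Conditioning on the path up to time $s$ and using Lemma~\ref{l.V}(a), we get $\|F\|_8\les1$. By \eqref{e.bad}, $\PP(F\ne0)=O(r^N)$ for every $N$. Hence $\|F\|_4=O(r^N)$ for every $N$, and \eqref{e.geo} completes the proof of \eqref{e.three}.

The rest is deterministic. Put $e_j=\|P_{s_j}-A_{s_j}\|$ and $M_j=\max(1,\|P_{s_j}\|)$. Self-adjointness gives $M_{j+1}=M_j^2$. Suppose that $e_0,\dots,e_j\le1$. Then $e_{i+1}\le3M_ie_i+r^{30}$ for $i\le j$. Also $M_j\le2r^{-3}$ by \eqref{e.three}, so that $\prod_{i\le j}M_i\le M_j^2\le4r^{-6}$. Since $2^J\le r^{-2}$,
\[
e_{j+1}\le(J+1)\,3^{J}\cdot4r^{-6}\cdot r^{30}\le r^{20}.
\]
The lemma follows by induction.

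\medskip
\noindent\emph{Proof of Lemma~\ref{l.replace}.} We treat $A_t$. For $\tilde A_t$ the last step is not needed. By \eqref{e.geo}, the terms with $k>20$ contribute $O(t^{-3/2}t^7)$. For $k\le20$ we make four replacements, using $F_t\le e$. Each changes the operator by $O(t^{-3/2}r^c)$ in mean square Hilbert--Schmidt norm.

First replace $\ell$ by $\hat\ell$. The error is given by \eqref{e.HS} with $\la m,m'\ra^k$ replaced by
\[
\la\ell,\ell'\ra^k-\la\ell,\hat\ell'\ra^k-\la\hat\ell,\ell'\ra^k+\la\hat\ell,\hat\ell'\ra^k,
\]
which is $O(r^c)$ in $L^1(\Q_x)$ by Lemma~\ref{l.loop}.

Next replace $\chi$ by $\chi^\circ$. The error is controlled by \eqref{e.HS}, the Cauchy--Schwarz inequality, (L), \eqref{e.exit} and Lemma~\ref{l.loop}.

Third, replace $\hat\ell$ by $\ell^\circ$. By \eqref{e.disc}, the $L^2$ norm of $|\hat\ell^{\otimes k}-(\ell^\circ)^{\otimes k}|_2$ is $\les\eta^{-31}r^{1/5}$, which suffices by (L).

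Finally replace $I_k$ by $\tilde I_k$. The integrand $f=\E_{x,y}[\chi^\circ F_t(\ell^\circ)^{\otimes k}]$ is constant on products of cells. Write $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to points with two coordinates in the same cell. By \eqref{e.disc},
\[
|f_1|_2^2\les r^{3/4}\eta^{-63},\qquad |f_2|_2^2\les\eta^{-60}.
\]
The variables $I_k(f_2)$ and $\tilde I_k(f_2)$ are the same multilinear form, evaluated at the standardized $\omega(Q)$ and $\xi(Q)$ respectively. Different cells are independent, so by \eqref{e.rho}
\[
\EE|I_k(f_2)-\tilde I_k(f_2)|^2=2\,k!\,(1-\varrho^k)|f_2|_2^2\les r^{5/12}\eta^{-60}.
\]
It remains to multiply by $p_t(x-y)^2$ and integrate.

\medskip
\noindent\emph{Proof of Lemma~\ref{l.polymer}.} Put $D=X-\tilde X$ and $Y=X+\tilde X$. A bar denotes centering.

\emph{Step 1: $\bar D$ is almost orthogonal to $\G$.} Let $I$ be a dyadic interval, and $s\le|I|$ dyadic. Bisect $I$ repeatedly, using \eqref{e.add}. The cross terms between intervals of length $s'$ are independent. By \eqref{e.cross}, their centered sum has $L^2$ norm $\les|I|^{1/2}(r^2/s')^{1/8}$. Summing over $s'\ge s$,
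\begin{equation}\label{e.local}
\Big\|\bar D(I)-\sum_{I'\subset I,\,|I'|=s}\bar D(I')\Big\|_2\les r^{1/8}\qquad\text{if }s\ge r/2,
\end{equation}
where the sum is over dyadic intervals.

Take $s\in(r/2,r]$ and $M=\sigma/s$. Let $I'$ be one of the $M$ intervals of length $s$ in a dyadic interval $I''$ of length $\sigma$. Write $\Delta'$ and $\Delta''$ for the increments of $B$ over $I'$ and $I''$, and $\phi(\Delta')=\E[\bar D(I')|\Delta']$. Then $\E[\bar D(I')|\G]=\E[\phi(\Delta')|\Delta'']$.

The function $\phi$ is centered. It is also even, since $D$ is invariant under $B\mapsto-B$. So its Hermite expansion starts in degree two. The correlation of $\Delta'$ and $\Delta''$ is $M^{-1/2}$, and therefore
\[
\|\E[\bar D(I')|\G]\|_2\le M^{-1}\|\bar D(I')\|_2\les M^{-1}\sqrt s\,\Lambda .
\]
Sum over $I'\subset I''$ by the triangle inequality, and then over $I''$ by independence. The result is $\les\sqrt{s/\sigma}\,\Lambda$. With \eqref{e.local} we obtain
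\begin{equation}\label{e.orth}
\|\E[\bar D(I)|\G]\|_2\les r^{1/8}\qquad\text{if }|I|\ge\sigma .
\end{equation}

\emph{Step 2: the constant $c_*$.} Let $I_1,I_2$ be adjacent dyadic intervals of the same length, at least $\sigma$. Let $b=Y(I_1\cup I_2)-Y(I_1)-Y(I_2)$. By \eqref{e.cross} and \eqref{e.disc}, $b$ is within $O(\eta^{1/4})$ of $2\la\ell^\circ(I_1),\ell^\circ(I_2)\ra$ in $L^2$. Hence
\begin{equation}\label{e.meas}
\|b-\E[b|\G]\|_2\les\eta^{1/4}.
\end{equation}
By Brownian scaling, for $s=2^jr^2$,
\[
\E\big[\bar D([0,s])\bar Y([0,s])\big]=\Var X([0,s])-\Var\tilde X([0,s])=\beta^4s\,\gamma_j,
\]
where $\gamma_j$ depends only on $j$ and $\varphi$. To compare $\gamma_j$ with $\gamma_{j-1}$, take $r^2=2^{-j}$ and let $I_1,I_2$ be the halves of $I=[0,1]$. By independence of the two halves,
\[
\beta^4(\gamma_j-\gamma_{j-1})=\E\big[(\bar D(I)-\bar D(I_1)-\bar D(I_2))\,\bar Y(I)\big]+\E\big[(\bar D(I_1)+\bar D(I_2))\,b\big].
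\]
The first term is $O(r^c)$ by \eqref{e.local} and Lemma~\ref{l.X}. In the second, replace $b$ by $\E[b|\G]$ using \eqref{e.meas}, and then apply \eqref{e.orth}. It is $O(r^c)$ as well. So $|\gamma_j-\gamma_{j-1}|\les2^{-cj}$, and we may define
\begin{equation}\label{e.cstar}
c_*=-\tfrac12\lim_{j\to\infty}\gamma_j .
\end{equation}
The $\gamma_j$ do not involve $\mu_r$, so this definition is not circular. On the interval $[0,t]$, where we work from now on,
\begin{equation}\label{e.var}
\E[\bar D\bar Y]=-2c_*\beta^4t+O(r^c).
\end{equation}

\emph{Step 3: the quadratic term.} By \eqref{e.orth}, $\E[\bar D\bar Y|\G]$ differs from $\Cov(D,Y|\G)$ by $O(r^c)$ in $L^1$. Cut $[0,t]$ into dyadic intervals $I$ of length $s\asymp\eta^{1/8}$, which is possible because $\delta\le10^{-4}$. The difference $Y-\sum_IY(I)$ is a sum of at most $1/s$ cross terms. By \eqref{e.meas}, it is within $O(\eta^{1/8})$ of a $\G$-measurable variable in $L^2$. Given $\G$, the paths on different intervals $I$ are independent. Using also \eqref{e.local} and Lemma~\ref{l.X},
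\[
\Big\|\Cov(D,Y|\G)-\sum_I\Cov(D(I),Y(I)|\G)\Big\|_1\les r^c .
\]
The terms of the sum are independent, each of $L^2$ norm $\les s\Lambda^2$. So the sum has standard deviation $\les\sqrt s\,\Lambda^2$. Thus $\E[\bar D\bar Y|\G]$ is within $O(r^c)$ of a constant in $L^1$, and \eqref{e.var} identifies the constant:
\begin{equation}\label{e.quad}
\big\|\E[\bar D\bar Y|\G]+2c_*\beta^4t\big\|_1\les r^c .
\end{equation}
The variables in \eqref{e.orth} and \eqref{e.quad} have $L^8$ norm $\les\Lambda^2$. By interpolation, both are $O(r^c)$ in $L^4$.

\emph{Step 4.} For $x\le1$ we have $|e^x-1-x-x^2/2|\le|x|^3$. By \eqref{e.bad} and Lemma~\ref{l.X}, $F_t-\tilde F_t$ equals
\[
D+\tfrac12DY=\big(1+\tfrac12\E Y\big)\bar D+\big(\tfrac12\bar D\bar Y+\E D\big)+\tfrac12Y\,\E D
\]
up to $O(t^{3/2}\Lambda^3)$ in $L^4$. The same lemma gives $\E D=c_*\beta^4t+O(r)$. After conditioning on $\G$, the first two terms on the right are $O(r^c)$ in $L^4$, by \eqref{e.orth} and \eqref{e.quad}. The third is $O(t^{3/2}\Lambda)$. This proves the lemma, and with it the theorem.

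\appendix
\section{Technical lemmas}

\subsection{Discretization of the path}

\begin{lemma}
For every dyadic interval $I\subset[0,1]$ and every $p$, the functions $\hat\ell=\hat\ell(I)$ and $\ell^\circ=\ell^\circ(I)$ satisfy
\begin{equation}\label{e.disc}
|\hat\ell|_2+|\ell^\circ|_2\les\eta^{-3/2},\qquad\sup\ell^\circ\les\eta^{-3},\qquad\big\|\,|\hat\ell-\ell^\circ|_2\big\|_p\les\eta^{-5/2}r^{1/5}.
\end{equation}
On the time interval $[0,t]$,
\begin{equation}\label{e.exit}
\int_U\PP_x(\chi\ne\chi^\circ)\,dx\les r^c .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds are immediate. The third follows from
\[
\big|\varphi_\eta\star\varphi_r(z-\cdot)-\varphi_\eta(z'-[\,\cdot\,])\big|_2\les\eta^{-5/2}\big(|z-z'|+r^{1/4}\big)
\]
and $\|\sup_{u\le1}|B_u-B_{[u]}|\,\|_p\les\sqrt{\sigma\Lambda}$.

Let $\tau$ be the exit time from $U$. If $\chi\ne\chi^\circ$, then $\tau\le t$ although $B_{i\sigma}\in U$ for all $i\sigma\le t$. By the Markov property and the invariance of Lebesgue measure,
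\[
\int_U\PP_x(t-r^{1/4}<\tau\le t)\,dx\le\int_U\PP_x(\tau\le r^{1/4})\,dx\les r^{1/8}.
\]
If $\tau\le t-r^{1/4}$, use an exterior cone at $B_\tau$. For each $\rho=2^ir^{1/6}\le r^{1/7}$, consider the first exit after $\tau$ from the ball of radius $\rho$ around $B_\tau$. Given the path up to the exit from the ball of radius $\rho/2$, this exit occurs at distance $\gtrsim\rho$ from $U$ with probability bounded below. The number of radii is of order $\Lambda$, so all attempts fail with probability $O(r^c)$. Outside an event of probability $O(r)$, the attempts end before $\tau+r^{1/4}$, and $\sup_{u\le1}|B_u-B_{[u]}|\le r^{1/5}$. A successful attempt then forces $\chi^\circ=0$.
\end{proof}

\subsection{Estimates on intersections}

For $s\ge r^2$ and a bounded, compactly supported $V\ge0$, let $\Theta_s(V)$ be the least $\Theta$ such that
\[
\int_{|y-z|\le\rho}V(y)\,dy\le\Theta\min(s^{1/4}\rho^{3/2},s)\qquad\text{for all }z,\rho .
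\]
Summation over annuli gives
\begin{equation}\label{e.ann}
\int_{|y-z|\le\rho}\frac{V(y)}{|y-z|}\,dy\les\Theta_s(V)s^{1/4}\rho^{1/2},\qquad\K(V)\les\Theta_s(V)\sqrt s .
\end{equation}

\begin{lemma}\label{l.V}
Let $\ell,\tilde\ell,\hat\ell$ be taken on $[0,s']$ with $s'\le s$, and let $m$ be any of them. Uniformly in the starting point and in the deterministic function $V$:
\begin{itemize}
\item[(a)] $\E\la m,V\ra^p\le p!\,(C\K(V))^p$ for all integers $p\ge1$, with $C$ independent of $p$;
\item[(b)] $\|\Theta_s(m)\|_p\les1$ for all $p$;
\item[(c)] $\|\la\ell-\tilde\ell,V\ra\|_2\les\Theta_s(V)s^{3/8}r^{1/4}$ and $\|\la\tilde\ell-\hat\ell,V\ra\|_2\les\Theta_s(V)s^{3/8}\eta^{1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\hat\ell$ is an average of translates of $\tilde\ell$, it needs no separate treatment in (a) and (b). Write $|z|_r=\max(|z|,r)$, and let $T_y$ be the hitting time of $\{|\cdot-y|\le r\}$.

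(a) From any point within distance $r$ of $y$, the probability that $T_{y'}<\infty$ is at most $2r/|y-y'|_r$. Ordering $T_{y_1},\dots,T_{y_p}$ and applying the strong Markov property gives, for $m=\ell$,
\begin{equation}\label{e.kac}
\E\la m,V\ra^p\le p!\,(C\K(V))^{p-1}\E\la m,V\ra,\qquad\E\la m,V\ra\le C\K(V).
\end{equation}
For $m=\tilde\ell$, the same bounds follow from Kac's moment formula.

(b) Cutting time into intervals of length $r^2$ shows that $\|\int m\|_p\les s$. This takes care of $\rho\ge\sqrt s$. For $\rho=2^{-i}\sqrt s$, apply \eqref{e.kac} to the indicators of the cubes $Q$ of a grid of side $\rho$. As $\K(1_Q)\les\rho^2$, we get $\sum_Q\E\la m,1_Q\ra^p\les\rho^{2p-2}s$. Hence
\[
\big\|\max_Q\la m,1_Q\ra\big\|_p\les s^{1/4}\rho^{3/2}\,2^{-i(1/2-2/p)} .
\]
For $p>4$ the last factor is summable in $i$.

(c) We may assume $\Theta_s(V)=1$. Let $g=\beta\,G\star\varphi_r$. Then $\frac12\Delta g=-\beta\varphi_r$, $g(z)\les|z|_r^{-1}$ and $|\nabla g(z)|\les|z|_r^{-2}$. By Newton's theorem and \eqref{e.nu}, $g=\sqrt\nu$ on the sphere of radius $r$. It\^o's formula between $T_y$ and $s'$ yields
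\begin{align*}
\tilde\ell(y)-\ell(y)={}&\int_0^{s'}1_{\{T_y\le u\}}\nabla g(B_u-y)\cdot dB_u-1_{\{T_y\le s'\}}\,g(B_{s'}-y)\\
&+1_{\{|B_0-y|<r\}}\big(g(B_0-y)-\sqrt\nu\big).
\end{align*}
Integrate against $V$. The last term contributes $O(s^{1/4}r^{1/2})$. In the second term, split the integral at distance $\rho=r^{1/2}s^{1/4}$ from $B_{s'}$. By \eqref{e.ann} it is $\les s^{1/4}\rho^{1/2}+r\rho^{-1}\la\ell,V\ra$, which has $L^2$ norm $\les s^{3/8}r^{1/4}$ by (a).

For the stochastic integral, let $d=|y-y'|_r$. Then
\[
\PP(T_y\vee T_{y'}<\infty)\les r^2d^{-1}\big(|B_0-y|^{-1}+|B_0-y'|^{-1}\big).
\]
At time $T_y\vee T_{y'}$ the path is at a point $z_0$ within $r$ of $y$ or $y'$. For such a point,
\[
\int G(z-z_0)\,|z-y|_r^{-2}|z-y'|_r^{-2}\,dz\les d^{-2}\log(2d/r).
\]
By It\^o's isometry and the strong Markov property, the second moment of the stochastic integral is
\[
\les r^2\,\K(V)\sup_y\int V(y')\,d^{-3}\log(2d/r)\,dy'\les r^2\cdot\sqrt s\cdot s^{1/4}r^{-3/2}.
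\]
This proves the first bound.

For the second, $\la\tilde\ell-\hat\ell,V\ra=\int_0^{s'}f(B_u)\,du$ with $f=\beta\varphi_r\star(V-\varphi_\eta\star V)$. By Newton's theorem, $0\le G-G\star\varphi_\eta\le G\,1_{\{|\cdot|\le\eta\}}$. So \eqref{e.ann} gives $\sup|G\star f|\les s^{1/4}\eta^{1/2}$ and $\sup G\star|f|\les\sqrt s$. For every $z$ and $u$ we have $|\E_z\int_0^uf(B_v)\,dv|\le2\sup|G\star f|$. By the Markov property, the second moment is at most $4\sup(G\star|f|)\sup|G\star f|\les s^{3/4}\eta^{1/2}$.
\end{proof}

\begin{lemma}\label{l.X}
Let $s$ be dyadic. Let the subscripts $1,2$ refer to two adjacent intervals of length $s$. Then, for every $p$,
\begin{equation}\label{e.cross}
\begin{gathered}
\|\la\ell_1,\ell_2\ra\|_p+\|\la\tilde\ell_1,\tilde\ell_2\ra\|_p\les\sqrt s,\\
\|\la\ell_1,\ell_2\ra-\la\tilde\ell_1,\tilde\ell_2\ra\|_2\les s^{3/8}r^{1/4},\qquad\|\la\tilde\ell_1,\tilde\ell_2\ra-\la\hat\ell_1,\hat\ell_2\ra\|_2\les\eta^{1/4}.
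\end{gathered}
\end{equation}
On $[0,s]$ we have $\|X\|_p+\|\tilde X\|_p\les\sqrt s\,\Lambda$ and $\E[X-\tilde X]=c_*\beta^4s+O(r)$.
\end{lemma}

\begin{proof}
Seen from their common endpoint, the two pieces of path are independent Brownian motions, one of them reversed in time. Change one factor at a time, condition on the piece that determines the other factor, and apply Lemma~\ref{l.V}. This gives \eqref{e.cross}.

Bisect $[0,s]$ down to length $r^2$, using \eqref{e.add}. On an interval of length $r^2$, both $\nu|S|$ and $|\tilde\ell|_2^2$ have $L^p$ norm $\les r$. Each of the $O(\Lambda)$ levels therefore consists of at most $s/s'$ independent terms of $L^p$ norm $\les\sqrt{s'}$, where $s'$ is the length at that level. By the Marcinkiewicz--Zygmund inequality, the centered versions of $X$ and $\tilde X$ have $L^p$ norm $\les\sqrt s\,\Lambda$.

It remains to compute the means. Spitzer's formula \cite{Spitzer} states that
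\[
\E|S([0,s])|=2\pi rs+4r^2\sqrt{2\pi s}+\tfrac43\pi r^3 .
\]
It gives
\[
\E X=-\frac{\beta^2\sqrt{2\pi s}}{\pi^2}-\frac{\beta^4}{2\pi^2}\Lambda s+c_*\beta^4s+O(r).
\]
Let $\kappa(u)=p_u\star\varphi_r\star\varphi_r(0)$. Then $\int_0^\infty\kappa=r^{-1}\int\varphi\,(G\star\varphi)$, and
\[
0\le(2\pi u)^{-3/2}-\kappa(u)\les u^{-3/2}\min(1,r^2/u).
\]
Consequently
\[
\E\tilde X=-\beta^2\int_0^\infty\min(u,s)\kappa(u)\,du-\frac{\beta^4}{2\pi^2}\Lambda s=-\frac{\beta^2\sqrt{2\pi s}}{\pi^2}-\frac{\beta^4}{2\pi^2}\Lambda s+O(r).\qedhere
\]
\end{proof}

\begin{lemma}\label{l.loop}
Take $s=t$. Let $m\in\{\ell,\tilde\ell,\hat\ell\}$ and $n'\in\{\ell',\tilde\ell',\hat\ell'\}$. Under $\Q_x$, for every $p$,
\[
\|\la m,n'\ra\|_p+\|\la\ell^\circ,\ell^{\circ\prime}\ra\|_p\les1,\qquad\|\la m,n'\ra-\la\hat\ell,\hat\ell'\ra\|_p\les r^c,
\]
where $c$ may depend on $p$.
\end{lemma}

\begin{proof}
Let the subscripts $1,2$ refer to the halves of $[0,t]$. Then $m=m_1+m_2-o$, where $o=\sqrt\nu\,1_{S_1\cap S_2}$ if $m=\ell$, and $o=0$ otherwise. By (L) and Lemma~\ref{l.V} with $V=n'$,
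\[
\|\la m_i,n'\ra\|_p\les1,\qquad\|\la m_i-\hat\ell_i,n'\ra\|_2\les\eta^{1/4}.
\]
This gives the moment bound for $\la m,n'\ra$. The one for $\ell^\circ$ follows by \eqref{e.disc}.

For the overlap, use $n'\le n'_1+n'_2$, property (L) with the paths exchanged, and Lemma~\ref{l.V}(a). They give $\Q_x[\la o,n'\ra]\les\E\K(o)$. Since $o\le\ell$ and $\int o\le\nu^{-1/2}\la\ell_1,\ell_2\ra$, splitting at distance $r^{1/2}$ gives
\[
\K(o)\les\Theta_t(\ell)\,r^{1/4}+r^{1/2}\la\ell_1,\ell_2\ra .
\]
The right side has expectation $O(r^{1/4})$. Hence $\la m,n'\ra=\la\hat\ell,n'\ra+O(r^c)$ in $L^1(\Q_x)$. The same argument with the paths exchanged replaces $n'$ by $\hat\ell'$. Interpolation with the moment bound gives the estimate in $L^p$.
\end{proof}

\end{document}
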